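\documentclass{amsart}
\usepackage{amssymb}
\title[Double Hurwitz cycles and variation of stability]{Double Hurwitz Cycles and Variation of Stability on the Compactified Universal Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\oM}{\overline{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tres}{Tres}
\DeclareMathOperator{\JK}{JK}

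\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove an ELSV-type formula for double Hurwitz cycles of every genus and dimension, from the double ramification cycle down to double Hurwitz numbers. Each chamber of polynomiality is a stability condition for sheaves of degree $g-1$, and so defines a compactified universal Jacobian of dimension $4g-3+n$. We construct one explicit class on the stack of semistable sheaves, polynomial in the ramification data and independent of the chamber. Its pushforward from each of these birational spaces is the Hurwitz cycle of the corresponding chamber. We deduce a wall crossing formula that is quadratic in Hurwitz cycles in all genera.
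\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ELSV formula \cite{ELSV} explains the polynomiality of single Hurwitz numbers by writing them as integrals over a fixed moduli space. Double Hurwitz numbers are only piecewise polynomial, which suggests that the moduli space should vary. In this paper we show that the variation of stability for compactified Jacobians accounts for all of their chamber dependence.

\subsection{Summary}

Fix $g\ge0$ and $n\ge2$ with $r=2g-2+n>0$, and let $\bx\in\bbZ^n$ have sum zero. The double Hurwitz cycle $\bbH_{g,k}(\bx)\in A_k(\oM_{g,n})$ is the virtual class of curves covering $\bbP^1$ with zeros and poles of orders $\bx$, and with all but $k$ of the other $r$ branch points fixed. For $k=0$ its degree is the double Hurwitz number $H_g(\bx)$. For $k=r-1$ it is $r$ times the double ramification cycle.

The hyperplanes $x_I:=\sum_{i\in I}x_i=0$ divide the space of such $\bx$ into chambers. Let $\fJ$ be the stack of stable pointed curves with a semistable rank one torsion-free sheaf $F$ of Euler characteristic zero. A chamber $\fc$ singles out an open substack $\oJ(\fc)\subset\fJ$: we require that the support of any nonzero subsheaf of Euler characteristic zero carry either all the markings, or a set $I$ of markings with $x_I>0$ on $\fc$. This is a smooth, proper, irreducible Deligne--Mumford stack of dimension $4g-3+n$, with a map $\pi$ to $\oM_{g,n}$. Different chambers give birational compactifications of the universal Picard variety.

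The integrand is made of the classes $\xi_i=c_1(F|_{p_i})$ and
\[
\Lambda=\hat A(T_{\fJ}-\pi^*T_{\oM_{g,n}})=1-\Lambda_2+\Lambda_4-\cdots .
\]
Sheaves with a filtration of length $r-k$ by semistable sheaves form stacks $j_\Gamma:\fF_\Gamma\to\fJ$, indexed by graphs $\Gamma$ and with normal bundles $N_\Gamma$. We set
\begin{equation}\label{eq:Omega}
\Omega_k(\bx)=(-1)^{3g-3+n-k}\sum_\Gamma\frac{r_\Gamma}{|\Aut\Gamma|}\;
j_{\Gamma*}\left\{\frac{\big[\,e^{\sum x_i\xi_i}\,\Lambda\,\big]_{4g-3+n-k}}{e(N_\Gamma)}\right\}.
\end{equation}
The subscript selects a codimension, and the braces denote a residue that removes the denominator (Definition \ref{def:braces}). The integer $r_\Gamma$ is defined in Section \ref{sec:comb}, and equals $1$ when $k=0$. The class $\Omega_k(\bx)$ is a polynomial in $\bx$, and no chamber enters its definition.

Our main result (Theorem \ref{thm:main}) is that, for $\bx\in\fc$,
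\[
\bbH_{g,k}(\bx)=\pi_*\big(\Omega_k(\bx)|_{\oJ(\fc)}\big),
\qquad\text{and in particular}\qquad
H_g(\bx)=\int_{\oJ(\fc)}\Omega_0(\bx).
\]
Piecewise polynomiality, the degree bound $4g-3+n-k$ and the parity of the polynomials can be read off from \eqref{eq:Omega} (Corollary \ref{cor:poly}). Tropical covers appear as monomial sections of a line bundle on the $\fF_\Gamma$ (Section \ref{sec:trop}).

We end by computing the effect of a change of stability (Theorem \ref{thm:wc}). The answer is a sum of products of two Hurwitz cycles, glued along the curves on which sheaves become unstable. Genus one serves as a running example.

\subsection{Context, motivation and further directions}

Goulden, Jackson and Vakil \cite{GJV} proved that double Hurwitz numbers are piecewise polynomial. In the one-part case they predicted an ELSV formula on a compactified Picard variety. Bayer, Cavalieri, Johnson and Markwig extended this prediction to all $\bx$ \cite[\S2.1]{Ca}. They asked for moduli spaces of dimension $4g-3+n$, constant on chambers, for which $\bx$ is a stability condition.

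Bertram, Cavalieri and Markwig \cite{BCM} raised two questions. The first is whether double Hurwitz numbers are tautological intersection numbers on such a birational family, with wall crossings coming from the birational maps. The second is how far the polynomial structure extends to Hurwitz loci of positive dimension, and they settled it in genus zero. Theorems \ref{thm:main} and \ref{thm:wc} answer the first question, and answer the second in every genus for the compactification by relative stable maps.

Our formula falls short of the conjecture in \cite{Ca} in one respect. That conjecture also prescribes the integrand $\Lambda/\prod(1-x_i\psi_i)$, which we do not obtain. With the usual $\psi$ classes this integrand has degree at most $3g-3+n$ in $\bx$, so for $g>0$ it cannot work on our spaces. We also note that $\Omega_k$ is supported on the boundary for $k<r-1$, and that our proof uses the degeneration formula. It would be interesting to see on $\fJ$ the lower bound on degrees that Johnson \cite{Jo} proved for Hurwitz numbers.

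Earlier intersection formulas use moduli of roots \cite{JPT,DL,BDKLM}, chamber-dependent corrections to $\psi$ classes \cite{CM}, or the logarithmic double ramification cycle \cite{CMR}. In none of them do the walls come from a variation of stability. Craw observed that the polytopes of \cite{CJM11} are governed by quiver stability (see \cite[\S2.1]{Ca}), and Cavalieri suggested in the same place a link with the Jacobians of \cite{KP}.

Several of our tools are borrowed. The relation between degree $g-1$ and orientations goes back to Beauville \cite{Be} and Alexeev \cite{Al}. Expressions like \eqref{eq:Omega} are familiar from nonabelian localization \cite{JK,TW}. Bae, Molcho and Pixton \cite{BMP} computed pushforwards from compactified Jacobians in terms of the double ramification formula by Fourier transform, and Lemma \ref{lem:DR} is a variant of their idea.

For Hurwitz numbers, there is a wall crossing formula with three factors \cite{CJM11}, and one with two factors for generating series \cite{Jo}. Wall crossings for Brill--Noether classes and for Chiodo integrals are studied in \cite{AP} and \cite{MV}. The proof of Theorem \ref{thm:wc} adapts the jump formula for partition functions \cite{Pa,BoV}.

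\section{Background and Notation}

We work over $\mathbb C$, with rational Chow groups. We write
\[
\varsigma(u)=e^{u/2}-e^{-u/2},\qquad S(u)=\varsigma(u)/u .
\]
The multiplicative class $\hat A$ sends a line bundle with first Chern class $u$ to $1/S(u)$. Throughout, $0\le k<r$ and $s=r-k$.

\subsection{Moduli spaces of maps and sheaves}\label{sec:moduli}

For $\bx$ with nonzero entries, let $\oM_{g,s}(\bbP^1,\bx)$ be the space of stable maps relative to $0$ and $\infty$, with marked relative points and $s$ further markings. Following \cite[\S3]{BCM}, we define
\[
\bbH_{g,k}(\bx)=\st_*\Big(\prod_{i=1}^s\psi_i\ev_i^*[pt]\cap[\oM_{g,s}(\bbP^1,\bx)]^{\rm vir}\Big).
\]
Here the product runs over the further markings, and $\st$ is the stabilization to $\oM_{g,n}$. The double ramification cycle $\DR_g(\mathbf a)\in A^g(\oM_{g,n})$ is the pushforward of the virtual class of rubber maps. Zero entries of $\mathbf a$ are allowed.

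A rank one torsion-free sheaf $F$ on a stable curve is \emph{semistable} if $\chi(F)=0$ and $\chi(G)\le0$ for all $G\subset F$. Let $\fJ=\fJ_{g,n}$ be the stack of stable pointed curves with such a sheaf, trivialized at $p_1$. The class $\bx\cdot\xi=\sum x_i\xi_i$ does not depend on this normalization, since $\sum x_i=0$.

The stack $\fJ$ is a smooth quotient stack of dimension $4g-3+n$. We recall its local structure \cite{Fa,CMKV}. The smoothing parameter of a node at which $F$ is free is a local coordinate. That of a node at which $F$ is not free is a product $ab$ of two coordinates, and the sheaf remains non-free exactly on $a=b=0$. Different nodes involve different coordinates.

A \emph{stability condition} is a function on subcurves of the form
\[
\theta(Y)=\sum_{p_i\in Y}y_i-\delta\deg\omega^{\log}|_Y,\qquad y_i,\delta\in\bbR,\quad \sum y_i=\delta r,
\]
which vanishes on no proper nonempty subcurve of any stable curve. Let $F^Y\subset F$ be the subsheaf of sections supported on $Y$, and call $Y$ \emph{tight} if $\chi(F^Y)=0$. A semistable sheaf is \emph{$\theta$-stable} if $\theta(Y)>0$ for every proper nonempty tight $Y$.

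This is stability for a small nondegenerate perturbation of the polarization $\frac12\deg\omega$. So the $\theta$-stable sheaves form an open substack $\oJ(\theta)\subset\fJ$, which is an irreducible Deligne--Mumford stack, and $\pi:\oJ(\theta)\to\oM_{g,n}$ is representable, flat and proper \cite{Es,KP}. These definitions also make sense for $n=1$.

Given a chamber $\fc$, take $\delta>0$ very small and $\mathbf y$ very close to a point of $\fc$. If $Y$ is a proper subcurve with set of markings $I$, then $\theta(Y)$ is negative for $I=\emptyset$, is positive for $I=\{1,\dots,n\}$, and otherwise has the sign of $x_I$ on $\fc$. Hence $\oJ(\theta)$ is the stack $\oJ(\fc)$ of the introduction.

\subsection{Combinatorial set-up}\label{sec:comb}

A \emph{graph} is a connected stable graph of genus $g$ with $n$ legs, $s$ vertices and no loops. We write $V$ and $E$ for its vertices and edges. A vertex $v$ has genus $g_v$ and $n_v$ \emph{flags}, meaning legs and half-edges. Put
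\[
r_\Gamma=\prod_v(2g_v-2+n_v),\qquad g'=\sum_vg_v=g-|E|+s-1,
\]
and let $\gl:\oM_\Gamma=\prod_v\oM_{g_v,n_v}\to\oM_{g,n}$ be the gluing map.

An \emph{ordered graph} has its vertices labelled $1,\dots,s$, and its automorphisms preserve the labels. Each edge $e=(h,h')$ is directed from the half-edge $h$ at the smaller vertex (the tail) to the half-edge $h'$ at the larger one (the head). The sum in \eqref{eq:Omega} is over ordered graphs.

Given $w\in\bbZ^E$, let $\mathbf a_v(w)$ be the vector indexed by the flags at $v$, with entries $x_i$ at legs, $-w_e$ at tails and $w_e$ at heads. We call $w$ a \emph{flow} if every $\mathbf a_v(w)$ has sum zero. A \emph{tropical cover} is an ordered graph with a strictly positive flow.

Introduce variables $t_v$, and set $t_e=t_{\rm tail}-t_{\rm head}$. Let $R_\Gamma$ be the ring generated by the $t_e^{\pm1}$ over $\mathbb Q$. For a spanning tree $T$ put $t_T=\prod_{e\in T}t_e$, and let $\mathcal S_\Gamma$ be the span of the fractions $1/t_T$. By \cite{BrV},
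\[
R_\Gamma=\mathcal S_\Gamma\oplus\sum_v\partial_{t_v}R_\Gamma .
\]
The projection $\Tres:R_\Gamma\to\mathcal S_\Gamma$ is the \emph{total residue}. It vanishes outside degree $1-s$, and so extends to formal series.

Let $\theta\in\bbR^V$ have sum zero, with $\theta(U):=\sum_{v\in U}\theta(v)\ne0$ for all proper nonempty $U\subset V$. A stability condition gives such a vector by evaluation on the subcurves indexed by $V$. For $e\in T$, let $w_e^T$ be the value of $\theta$ on the tail side of $T\smallsetminus e$. We call $T$ \emph{positive} if all $w^T_e>0$. There is a linear form $\langle\theta,\cdot\rangle$ on $\mathcal S_\Gamma$ sending $1/t_T$ to $1$ if $T$ is positive and to $0$ otherwise \cite{JK,BrV}.

We say that $\theta$ is \emph{adapted to $\fc$} if $\theta(U)$ has the sign of $x_I$ on $\fc$ whenever the set $I$ of legs on $U$ is proper and nonempty. We write $\bx\cdot t=\sum x_it_{v(i)}$, where $v(i)$ is the vertex carrying leg $i$.

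\begin{lemma}\label{lem:flows}
Let $\Gamma$ be an ordered graph, $\theta$ adapted to $\fc$, and $\bx\in\overline\fc$ integral. If the polynomial $P(w)$ is divisible by $\prod w_e$, then
\[
\Big\langle\theta,\ \Tres\Big(e^{\bx\cdot t}\sum_{w\in\bbZ_{\ge0}^E}P(w)e^{-\sum w_et_e}\Big)\Big\rangle=\sum_{\text{\rm positive flows }w}P(w).
\]
The series on the left is summed to a rational function of the $e^{-t_e}$, and then expanded at $t=0$.
\end{lemma}

\begin{proof}
The $t_e$ form a unimodular system in an open half-space. Suppose that $\theta$ lies in the cone they span. The residue formula for partition functions (\cite[Formula 2]{BaV}, \cite{SV}) applies to $\bx$, which lies in the closure of the chamber of $\theta$. It says that, for any integers $m_e\ge1$,
\[
\Big\langle\theta,\ \Tres\frac{e^{\bx\cdot t}}{\prod(1-e^{-t_e})^{m_e}}\Big\rangle=\sum_{\text{flows }w\ge0}\ \prod_e\binom{w_e+m_e-1}{m_e-1}.
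\]
These products of binomials span all polynomials, which proves the claim.

If $\theta$ lies outside the cone, no tree is positive and the left side is zero. In that case some set $U$ with no incoming edges has $\theta(U)<0$. The legs on $U$ then have total weight at most zero, so there is no positive flow.
\end{proof}

\section{Hurwitz Cycles and Filtered Sheaves}

\subsection{Degenerating the target}

We first record the extension to all genera of the boundary expression in \cite[\S3]{BCM}. The argument is standard.

\begin{lemma}\label{lem:deg}
We have
\[
\bbH_{g,k}(\bx)=\sum_{\Gamma\text{ \rm ordered}}\frac{r_\Gamma}{|\Aut\Gamma|}\sum_{\text{\rm positive flows }w}\ \prod_ew_e\ \gl_*\prod_v\DR_{g_v}(\mathbf a_v(w)).
\]
\end{lemma}

\begin{proof}
Degenerate $\bbP^1$ to a chain of $s$ lines, with the $i$-th point condition on the $i$-th line. The degeneration formula \cite{Li,AF} expresses $\bbH_{g,k}(\bx)$ by gluing the classes of connected relative maps to the individual lines. Each term is weighted by the product of the contact orders at the nodes, divided by the number of automorphisms.

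Consider a connected piece of genus $\gamma$ with profile $\mathbf a$ of length $m$, where $2\gamma-2+m>0$. Let $f:\oM_{\gamma,m+1}\to\oM_{\gamma,m}$ be the forgetful map. By rigidification \cite[Lemma 2]{MP}, a marking with insertion $\ev^*[pt]$ produces the class $\DR_\gamma(\mathbf a,0)=f^*\DR_\gamma(\mathbf a)$. Since $f_*f^*=0$, the divisor equation shows that such a piece contributes zero if it has no marking.

Stabilization does not contract the component carrying the marking, so it preserves the $\psi$ class there. A marked piece therefore contributes
\[
f_*\big(\psi_{m+1}f^*\DR_\gamma(\mathbf a)\big)=(2\gamma-2+m)\DR_\gamma(\mathbf a).
\]

The remaining pieces have $(\gamma,m)=(0,2)$. With a marking they vanish for dimension reasons. Without one they are trivial covers of some degree $w$, and their factor $1/w$ cancels one contact order. Erasing them leaves a tropical cover with the stated weight.
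\end{proof}

For $k=0$ only trivalent graphs with rational vertices have positive flows, and Lemma \ref{lem:deg} is the formula of \cite{CJM10} for $H_g(\bx)$.

\subsection{Stacks of filtrations}

Let $\Gamma$ be an ordered graph. An object of $\fF_\Gamma$ consists of:
\begin{itemize}
\item for each vertex, a curve $C_v\in\oM_{g_v,n_v}$ with a semistable sheaf $F_v$;
\item for each edge $e=(h,h')$, a linear map $\alpha_e:F_{\rm head}|_{p_{h'}}\to F_{\rm tail}(p_h)|_{p_h}$;
\item a trivialization at $p_1$.
\end{itemize}
Thus $\fF_\Gamma$ is the total space of a sum of line bundles $U_e$ over $\prod_v\fJ_{g_v,n_v}\times(B\Gm)^{s-1}$. It is smooth of dimension $4g-3+n-|E|$. For a flag $h$ at $v$ put $\xi_h=c_1(F_v|_{p_h})$, and for an edge put
\[
u_e=c_1(U_e)=\xi_h-\xi_{h'}-\psi_h,\qquad u_e'=\xi_{h'}-\xi_h-\psi_{h'}.
\]

On the glued curve, define
\[
F=\Big\{\sigma\in\bigoplus_vF_v\Big(\sum_{\text{tails $h$ at }v}p_h\Big)\ :\ \sigma(p_h)=\alpha_e\,\sigma(p_{h'})\ \text{ for all }e\Big\}.
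\]
This sheaf is free at the node $e$ exactly when $\alpha_e\ne0$. It has a filtration with successive quotients $F_1,\dots,F_s$, where $F_1$ is a subsheaf. So it is semistable, and we obtain a map $j_\Gamma:\fF_\Gamma\to\fJ$.

For a subcurve $Y$ with parts $Y_v\subset C_v$, counting the conditions imposed at the nodes gives
\begin{equation}\label{eq:chi}
\chi(F^Y)=\sum_v\chi(F_v^{Y_v})-\#\{e:\ \alpha_e\ne0,\ p_{h'}\in Y_{\rm head},\ p_h\notin Y_{\rm tail}\}.
\end{equation}
Hence $Y$ is tight if and only if every $Y_v$ is tight and no edge with $\alpha_e\neq0$ points into $Y$ from outside.

\begin{lemma}\label{lem:normal}
The map $j_\Gamma$ is finite and unramified. Its normal bundle $N_\Gamma$ is a sum of line bundles with first Chern classes $u'_e$. If $\Lambda_v$ denotes the class $\Lambda$ of $\fJ_{g_v,n_v}$, then
\begin{equation}\label{eq:Lambda}
j_\Gamma^*\Lambda=\prod_v\Lambda_v\ \prod_e\frac{S(u_e+u_e')}{S(u_e)\,S(u_e')}.
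\end{equation}
\end{lemma}

\begin{proof}
Every filtration whose quotients are semistable sheaves $F_v$ on the curves $C_v$ comes from unique maps $\alpha_e$. Indeed, near the node $e$ the sheaf $F$ is an extension of $F_{\rm head}$ by $F_{\rm tail}$. Multiplication by a coordinate on the tail branch sends $F$ into $F_{\rm tail}$. This embeds $F$ in $F_{\rm tail}(p_h)\oplus F_{\rm head}$ as the preimage of the graph of a map $\alpha_e$. The argument works in families.

The filtration is determined by $F$, since its $i$-th step consists of the sections supported on $C_1\cup\dots\cup C_i$. So $\fF_\Gamma\to\fJ\times_{\oM_{g,n}}\oM_\Gamma$ is a monomorphism.

It is also proper. Over a discrete valuation ring, a filtration of the generic fibre extends uniquely with flat quotients. In the special fibre its steps have $\chi=0$. They are therefore saturated, by semistability of $F$, and the quotients are torsion-free and semistable. Our monomorphism is thus a closed immersion, and $j_\Gamma$ is finite and unramified because $\gl$ is.

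By the local structure of $\fJ$, the fibre product is locally given by equations $a_eb_e=0$, one for each edge, where $a_e$ is a unit if $F$ is free at $e$. As $\fF_\Gamma$ is smooth of the same dimension, we may name the coordinates so that it is the component on which all $b_e$ vanish. The map from $N_\Gamma$ to the normal bundle $\bigoplus_eT_h\otimes T_{h'}$ of $\gl$ is then diagonal, with entries $a_e$. The divisors $\{a_e=0\}$ and $\{\alpha_e=0\}$ are both the reduced locus where $F$ is not free at $e$. Hence
\[
N_\Gamma=\bigoplus_e T_h\otimes T_{h'}\otimes U_e^{-1}.
\]

Up to trivial summands, the pullback of $T_\fJ-\pi^*T_{\oM_{g,n}}$ is the sum of the corresponding classes at the vertices and of $N_\Gamma+\sum_e(U_e-T_h\otimes T_{h'})$. This gives \eqref{eq:Lambda}.
\end{proof}

We can now explain the braces in \eqref{eq:Omega}. Use \eqref{eq:Lambda} and $e(N_\Gamma)=\prod u'_e$ to write the fraction in \eqref{eq:Omega} as a homogeneous rational function $f$ of formal variables $\xi_h$, $\psi_h$ and the components of the $\Lambda_v$.

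\begin{defn}\label{def:braces}
In $f/\prod_eu_e$, replace $\xi_h$ by $\xi_h+t_v$ for each flag $h$ at each vertex $v$. Expand the result as a power series in the formal variables, with coefficients in $R_\Gamma$, and apply $\Tres$ to the coefficients. Write the outcome as $\sum_Tc_T/t_T$. We fix the $c_T$ by requiring $(c_T)_T$ to be orthogonal to all linear relations among the $1/t_T$. Then
\[
\{f\}=\sum_Tc_T\prod_{e\notin T}u_e\ \in\ A^*(\fF_\Gamma).
\]
\end{defn}

The $c_T$ are polynomials, and $\{f\}$ has the same degree as $f$. So $\Omega_k(\bx)$ has codimension $4g-3+n-k$, and dimension $k$.

Call an expression \emph{balanced} if it is unchanged when the $\xi_h$ at any one vertex are shifted by a common amount. The $c_T$ are balanced, because $\Tres$ kills derivatives.

\section{The ELSV-type Formula}

\begin{thm}\label{thm:main}
Let $\fc$ be a chamber, and let $\bx\in\overline\fc$ be an integer vector with nonzero entries. Then for $0\le k<r$,
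\[
\bbH_{g,k}(\bx)=\pi_*\big(\Omega_k(\bx)|_{\oJ(\fc)}\big)\ \in\ A_k(\oM_{g,n}).
\]
\end{thm}

The proof rests on the next three lemmas. The first determines the stable part of the support of $\{f\}$, and the other two compute pushforwards from it.

\begin{lemma}\label{lem:tree}
Let $\theta$ be a stability condition and $T$ a spanning tree of an ordered graph $\Gamma$. Let $Z_T\subset\fF_\Gamma$ be the locus where $\alpha_e=0$ for all $e\notin T$ and $F$ is $\theta$-stable. If $T$ is not positive, then $Z_T$ is empty. If $T$ is positive, then $Z_T\cong\prod_v\oJ(\theta_v)$ for suitable stability conditions $\theta_v$.
\end{lemma}

\begin{proof}
For $Y\subset C_v$, let $\hat Y$ be the union of $Y$ with the branches of $T$ attached to it, and put $\theta_v(Y)=\theta(\hat Y)$. This is a stability condition for $C_v$, in which a tail of $T$ has weight $-w_e^T$ and a head of $T$ has weight $w_e^T$.

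Suppose that $F$ is stable. By \eqref{eq:chi}, the tail side of each $e\in T$ is tight, so $w_e^T>0$. If $\alpha_e$ were zero, the head side would be tight too, which is impossible. If $Y\subset C_v$ is proper, nonempty and tight, then so is $\hat Y$, and so $\theta_v(Y)>0$. Thus $T$ is positive, $\alpha_e\ne0$ for $e\in T$, and each $F_v$ is $\theta_v$-stable.

Conversely, assume these three conditions, and let $Y$ be proper, nonempty and tight. Then
\[
\theta(Y)=\sum_v\theta_v(Y_v)+\sum_{e\in T\text{ leaving }Y}w^T_e-\sum_{e\in T\text{ entering }Y}w^T_e .
\]
By \eqref{eq:chi} the last sum is empty and all other terms are nonnegative. Since $\theta(Y)\neq0$, the sheaf $F$ is stable.

Finally, the nonzero maps $\alpha_e$ for $e\in T$ exactly rigidify the $s-1$ relative scalings of the sheaves $F_v$.
\end{proof}

\begin{lemma}\label{lem:DR}
Let $n\geq1$, let $\theta$ be any stability condition, and let $\mathbf a\in\bbZ^n$ have sum zero. Then, for $\pi:\oJ(\theta)\to\oM_{g,n}$,
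\[
\pi_*\big(e^{\mathbf a\cdot\xi}\Lambda\big)=(-1)^g\DR_g(\mathbf a)+(\text{\rm terms of codimension}>g).
\]
\end{lemma}

\begin{proof}
Consider the smooth stack of stable pointed curves $C$ with a line bundle $M$ of total degree zero, trivialized at $p_1$. Let $B$ be an open substack of finite type containing the locus of smooth curves and the section $\sigma_{\mathbf a}=\cO(\sum a_ip_i)$. Let $\bar e\subset B$ be the closure of the locus where $C$ is smooth and $M$ is trivial. Its class is the universal double ramification cycle, and
\[
\sigma_{\mathbf a}^*[\bar e]=\DR_g(\mathbf a)
\]
by \cite[Theorem 1 and Invariance III]{BHPSS}.

On $\oJ(\theta)\times_{\oM_{g,n}}B$ put $\cL=\det R\Gamma(F\otimes M)\otimes\det R\Gamma(F)^{-1}$. Let $K$ be its derived pushforward to $B$, a perfect complex. We claim that $K$ is supported on the union of $\bar e$ and a closed subset of codimension greater than $g$.

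Let $(C,M)$ lie in the support, so that $\cL$ has nonzero cohomology on the fibre $\oJ_C$. If $C$ is irreducible, Arinkin's vanishing theorem \cite{Ar} says that $M$ is trivial. Then $(C,M)\in\bar e$.

In general write $M=\cO(\sum b_jq_j)$ with smooth points $q_j$, so that $\cL=\bigotimes F|_{q_j}^{\,b_j}$ on $\oJ_C$. Let $G$ be the group of line bundles $L$ of multidegree zero on $C$. Pairs consisting of $L\in G$ and a nonzero vector in $\bigotimes L|_{q_j}^{\,b_j}$ form a commutative extension $\tilde G$ of $G$ by $\Gm$. It acts on $(\oJ_C,\cL)$ by tensor product. An eigenvector in cohomology gives a character that splits the extension. So the line bundle $\bigotimes L|_{q_j}^{\,b_j}$ on $G$ is trivial.

Let $\nu:\tilde C\to C$ be the normalization, and let $A$ be the Jacobian of $\tilde C$. Call a divisor on $\tilde C$ \emph{nodal} if it is supported over the nodes, with opposite coefficients at the two preimages of each node. As $C$ is connected, there is a nodal divisor $W$ such that $\nu^*M(W)$ has degree zero on every component. Our bundle on $G$ is the pullback of the bundle on $A$ that corresponds to $\nu^*M(W)$ under autoduality.

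The group $G$ is a torus torsor over $A$. So the kernel of $\Pic A\to\Pic G$ consists of the bundles attached to characters of the torus, and these correspond to nodal divisors of multidegree zero. It follows that $\nu^*M$ is the class of a nodal divisor.

There are countably many nodal divisors, and each imposes $\dim A$ conditions on $M$. Over the stratum of curves with $\ell$ components and $\eta$ nodes, the support therefore has codimension in $B$ at least $\eta+\dim A=g+\ell-1$. This proves the claim.

By excision, $\ch_i(K)=0$ for $i<g$, and $\ch_g(K)$ is a multiple of $[\bar e]$. Restricting to the Jacobian of a smooth curve shows that the multiple is $(-1)^g$ \cite[\S13]{Mu}.

Now pull back by $\sigma_{\mathbf a}$ and apply Grothendieck--Riemann--Roch. Up to a class from the base, $c_1(\cL)$ becomes $\mathbf a\cdot\xi$. The Todd class of $\pi$ is $e^{c_1(T_\pi)/2}\Lambda$. Here $c_1(T_\pi)=-\pi^*\lambda_1$, since $T_\pi$ is the pullback of the dual Hodge bundle on the locus of line bundles, whose complement has codimension at least two. Exponentials of divisors from the base do not affect the lowest term of a pushforward.
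\end{proof}

For a balanced power series $f$ in the $\xi_h$ and $\psi_h$, define
\[
I_\Gamma(f)=(-1)^{g'}\Big[\pi_*\Big(f\prod_v\Lambda_v\Big)\Big]_{g'}\ \in\ A^{g'}(\oM_\Gamma),
\]
where the pushforward is taken from $\prod_v\oJ(\theta_v)$.

\begin{lemma}\label{lem:I}
The class $I_\Gamma(f)$ is independent of the stability conditions $\theta_v$, and depends only on $f|_{\psi=0}$. For integer vectors $\mathbf a_v$ of sum zero,
\[
I_\Gamma\big(e^{\sum_v\mathbf a_v\cdot\xi}\big)=\prod_v\DR_{g_v}(\mathbf a_v).
\]
\end{lemma}

\begin{proof}
The formula is Lemma \ref{lem:DR} at each vertex. The same lemma shows that $I_\Gamma$ vanishes on the product of such an exponential with a nonconstant monomial in the $\psi_h$. Only the terms of $f$ of degree at most $2g'$ matter. Modulo higher terms, every balanced series is a linear combination of these exponentials times monomials in the $\psi_h$.
\end{proof}

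\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta$ be a stability condition defining $\oJ(\fc)$. It is adapted to $\fc$ on every graph.

Fix $\Gamma$. The class $\prod_{e\notin T}u_e$ is that of the subbundle where $\alpha_e=0$ for $e\notin T$. By Lemma \ref{lem:tree}, the contribution of $\Gamma$ is therefore the sum, over positive trees $T$, of the pushforward of $c_T$ from $Z_T$.

The stability conditions on $Z_T$ depend on $T$. However, $c_T$ has degree $2g'$, and is a homogeneous component of $\prod\Lambda_v$ times a balanced series. By Lemma \ref{lem:I}, all these pushforwards are computed by the one map $(-1)^{g'}I_\Gamma$, and we may set $\psi=0$.

With $\psi=0$ we have $u_e'=-u_e$, and \eqref{eq:Lambda} gives
\[
\frac{e^{\bx\cdot\xi}\,j_\Gamma^*\Lambda}{e(N_\Gamma)\prod_eu_e}=(-1)^{|E|}\,\frac{e^{\bx\cdot\xi}\prod_v\Lambda_v}{\prod_e\varsigma(\xi_h-\xi_{h'})^2}.
\]
Accordingly, set
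\[
\Phi_\Gamma(\bx)=\frac{e^{\bx\cdot\xi+\bx\cdot t}}{\prod_e\varsigma(\xi_h-\xi_{h'}+t_e)^2}.
\]
Summing coefficients over positive trees is the linear form $\langle\theta,\cdot\rangle$. The signs cancel, since $|E|+g'=g+s-1=3g-3+n-k$. We obtain
\begin{equation}\label{eq:push}
\pi_*\big(\Omega_k(\bx)|_{\oJ(\fc)}\big)=\sum_{\Gamma\text{ ordered}}\frac{r_\Gamma}{|\Aut\Gamma|}\,\gl_*I_\Gamma\big\langle\theta,\Tres\Phi_\Gamma(\bx)\big\rangle .
\end{equation}

Now $\varsigma(u)^{-2}=\sum_{w>0}we^{-wu}$. Applying Lemma \ref{lem:flows} to the coefficient of each monomial in the $\xi_h$ gives
\[
\big\langle\theta,\Tres\Phi_\Gamma(\bx)\big\rangle=\sum_{\text{positive flows }w}\ \prod_ew_e\ e^{\sum_v\mathbf a_v(w)\cdot\xi}.
\]
By Lemma \ref{lem:I}, the right side of \eqref{eq:push} is then the expression for $\bbH_{g,k}(\bx)$ in Lemma \ref{lem:deg}.
\end{proof}

Since $\Lambda$ has only components of even degree, the theorem has the following immediate consequence.

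\begin{cor}\label{cor:poly}
On each chamber $\fc$, the cycle $\bbH_{g,k}(\bx)$ is given by a polynomial $\bbH^\fc_{g,k}$ of degree at most $4g-3+n-k$. All its monomials have degree congruent to $4g-3+n-k$ modulo two.
\end{cor}

For $g=0$ the polynomiality is due to \cite{BCM}. For $k=r-1$ it is the polynomiality of the double ramification cycle, due to Pixton and Zagier and to Spelier \cite{Sp}, which we have not used.

\begin{example}\label{ex:12}
Let $g=1$, $k=0$ and $\bx=(d,-d)$. The graph with a separating edge has zero residue. There remains the graph with two parallel edges and one leg on each vertex. For its two orderings we compute
\[
\Tres\frac{e^{\pm dt}}{\varsigma(t)^4}=\pm\frac{d^3-d}{6}\cdot\frac1t .
\]
On the union of $\oJ(d>0)$ and $\oJ(d<0)$ we find
\[
\Omega_0(\bx)=\frac{d^3-d}{12}\,\big([z_+]-[z_-]\big).
\]
Here $z_+$ and $z_-$ are the two simple semistable sheaves on the two-gon that fail to be free at one node. Only $z_+$ is stable for $d>0$, and only $z_-$ for $d<0$. So $H_1(d,-d)=|d^3-d|/12$.
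\end{example}

\section{Tropical-Classical Correspondence}\label{sec:trop}

For Hurwitz numbers, the tropical count can be seen directly on $\fJ$. Let $\Gamma$ be an ordered trivalent graph with rational vertices. Each $F_v$ is $\cO_{\bbP^1}(-1)$, so
\[
\fF_\Gamma=[\mathbb C^E/\Gm^{\,r-1}].
\]
This is the stack of representations of the quiver $\Gamma$ of dimension $(1,\dots,1)$, rigidified by the scalars. By \eqref{eq:chi}, stability of the sheaf is stability of the representation. Thus the quiver varieties noticed by Craw occur in the fibres of $\oJ(\fc)$ over maximally degenerate curves, and the loci $Z_T$ are their torus fixed points.

A monomial $\prod\alpha_e^{w_e}$ is a section of $\bigotimes F|_{p_i}^{\,x_i}$ on $\fF_\Gamma$ exactly when $w$ is a nonnegative flow. Tropical covers are therefore the monomial sections that vanish wherever $F$ is not locally free.

Their multiplicities have a local origin as well. Each node contributes a direction tangent to $\fF_\Gamma$ and a direction normal to it. Together they give the factor $\varsigma(u_e)^{-2}$, in which $e^{-w_eu_e}$ has coefficient $w_e$.

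\section{Wall Crossings}

Let $\fc^+$ and $\fc^-$ be adjacent along the wall $x_I=0$, with $x_I>0$ on $\fc^+$. A sheaf that is stable for only one of them has a tight subcurve whose set of markings is $I$ or $I^c$. It is thus an extension of sheaves on two curves meeting in some number $m$ of nodes. Crossing the wall trades the projective space $\bbP^{m-1}$ of extensions in one order for that of extensions in the other. Our formula has one group of terms for each topological type of such a pair of connected curves.

Let $\bx^0$ be a general point of the common facet of $\fc^+$ and $\fc^-$. Write $\bx_I$ for the subvector of $\bx$ indexed by $I$. For $m\ge1$, let $\fc_I$ be the chamber, for vectors of length $|I|+m$, obtained from $\bx^0_I$ by appending $m$ very small negative entries and adjusting the other entries to restore the sum zero. Define $\fc_{I^c}$ in the same way. Let $\boxtimes$ denote the pushforward of a product of cycles under the map that glues the $m$ new markings in pairs.

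\begin{thm}[Wall crossing]\label{thm:wc}
For every integer vector $\bx$ of sum zero with $\epsilon=x_I>0$,
\[
\bbH^{\fc^+}_{g,k}(\bx)-\bbH^{\fc^-}_{g,k}(\bx)=
\sum\binom{s}{s_1}\sum_{\substack{w_1+\dots+w_m=\epsilon\\ w_i>0}}\frac{w_1\cdots w_m}{m!}\;
\bbH^{\fc_I}_{g_1,k_1}(\bx_I,-\mathbf w)\boxtimes\bbH^{\fc_{I^c}}_{g_2,k_2}(\bx_{I^c},\mathbf w).
\]
The first sum is over $m\ge1$, $g_1+g_2+m-1=g$ and $k_1+k_2=k$, subject to $1\le s_1\le s-1$, where $s_1=2g_1-2+|I|+m-k_1$.
\end{thm}

The polynomials on the right are evaluated at points that need not lie in their chambers.

\begin{proof}
We rewrite \eqref{eq:push} as a sum over unordered graphs, compute the jump of the residue for each graph, and collect terms.

\emph{Unordered graphs.} The series $\Phi_\Gamma$ does not depend on the ordering of $\Gamma$. For an unordered graph, let $\JK_\theta$ be the sum of $\langle\theta,\Tres(\cdot)\rangle$ over all orderings of the vertices. Direct a spanning tree $T$ so that all $w^T_e$ are positive. Then $\JK_\theta(1/t_T)$ is the number $o(T)$ of orderings compatible with these directions.

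Lemmas \ref{lem:flows}, \ref{lem:deg} and \ref{lem:I} give, at integer points of $\fc$ and hence as polynomials,
\begin{equation}\label{eq:JK}
\bbH^\fc_{g,k}(\bx)=\sum_{\Gamma\text{ unordered}}\frac{r_\Gamma}{|\Aut\Gamma|}\,\gl_*I_\Gamma\big(\JK_\theta\Phi_\Gamma(\bx)\big).
\end{equation}
Here $\theta$ may be any vector adapted to $\fc$, chosen separately for each $\Gamma$.

\emph{A path across the wall.} Fix $\Gamma$, and fix very small generic numbers $\delta_v>0$. Put $\theta(v)=\sum_{v(i)=v}y_i-\delta_v$, where $\sum y_i=\sum\delta_v$. Move $\mathbf y$ along a short segment near $\bx^0$, so that $\theta$ starts adapted to $\fc^-$ and ends adapted to $\fc^+$.

Up to taking complements, the sets $V_1\subset V$ on which $\theta$ changes sign are those whose set of legs is $I$. Each changes sign once, from negative to positive, and they do so one at a time.

Consider the moment when $\theta(V_1)=0$. Let $m$ be the number of edges between $V_1$ and its complement $V_2$, and let $s_1=|V_1|$. Cutting these edges gives graphs $\Gamma_1$ and $\Gamma_2$, possibly disconnected. Let $\theta_1$ and $\theta_2$ be the restrictions of $\theta$. Since $\theta$ is negative on every nonempty set of vertices carrying no original leg, $\theta_1$ is adapted to $\fc_I$ and $\theta_2$ to $\fc_{I^c}$.

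\emph{The jump.} For $f\in R_\Gamma$, add $\tau$ to the variables $t_v$ with $v\in V_1$, expand at $\tau=\infty$, and let $\rho(f)$ be the coefficient of $\tau^{-1}$. We claim that $\JK_\theta(f)$ jumps by
\begin{equation}\label{eq:jump}
\binom{s}{s_1}(\JK_{\theta_1}\otimes\JK_{\theta_2})\,\rho(f)
\end{equation}
if $\Gamma_1$ and $\Gamma_2$ are connected, and does not jump otherwise.

In the connected case $\rho(f)$ lies in $R_{\Gamma_1}\otimes R_{\Gamma_2}$, because the coefficient of $\tau^{-1}$ is invariant under translation of $\tau$. The map $\rho$ commutes with derivatives. So it suffices to check the claim for $f=1/t_T$.

If $T$ has more than one edge between $V_1$ and $V_2$, then no $w^T_e$ changes sign, and $\rho(f)=0$. This is always the situation when $\Gamma_1$ or $\Gamma_2$ is disconnected.

Otherwise $T$ consists of trees $T_1$ and $T_2$ joined by an edge $e$, which is the only edge to reverse direction. Let $T^-$ and $T^+$ be the directed trees before and after. The value on $1/t_{T^+}=-1/t_{T^-}$ jumps by
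\[
o(T^+)+o(T^-)=\binom{s}{s_1}o(T_1)\,o(T_2).
\]
Since $\rho(1/t_{T^+})=1/(t_{T_1}t_{T_2})$, this agrees with \eqref{eq:jump}.

\emph{Computing $\rho(\Phi_\Gamma)$.} Direct the $m$ cut edges from $V_1$ to $V_2$, and put $z=e^{-\tau}$. The part of $\Phi_\Gamma$ that depends on $\tau$ is $z^{-\epsilon}Q(z)$, where
\[
Q(z)=\prod_{e\text{ cut}}\ \sum_{w>0}w\,z^we^{-w(\xi_h-\xi_{h'}+t_e)}.
\]
The coefficient in $Q$ of each monomial in the $\xi_h$ is a rational function of $z$. It is bounded at infinity, and for small $t$ all its poles are near $z=1$.

The operator $\rho$ takes the sum of the residues in $\tau$ at these poles. As $\epsilon>0$, the residue theorem identifies this sum with the coefficient of $z^\epsilon$ in $Q$. Thus
\[
\rho(\Phi_\Gamma(\bx))=\sum_{w_1+\dots+w_m=\epsilon}w_1\cdots w_m\ \Phi_{\Gamma_1}(\bx_I,-\mathbf w)\,\Phi_{\Gamma_2}(\bx_{I^c},\mathbf w).
\]

\emph{Collecting terms.} Both $r_\Gamma$ and $I_\Gamma$ factor over $\Gamma_1$ and $\Gamma_2$. A pair $(\Gamma,V_1)$ with a numbering of the cut edges is the same thing as a pair $(\Gamma_1,\Gamma_2)$ of graphs with $m$ numbered extra legs each. Forgetting the numbering accounts for the factor $1/m!$. Summing the jumps and applying \eqref{eq:JK} to $\Gamma_1$ and $\Gamma_2$ gives the theorem.
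\end{proof}

In genus zero only $m=1$ occurs, and Theorem \ref{thm:wc} is the classical wall crossing formula of \cite{BCM}.

\begin{example}
Let $g=1$, $k=0$ and $\bx=(\epsilon,b,-d)$ with $d=b+\epsilon$, and cross the wall $\epsilon=0$ where $b>0$.

The term $m=1$ has $g_1=1$. By Example \ref{ex:12} it contributes $3\epsilon\cdot\frac{\epsilon^3-\epsilon}{12}$. The term $m=2$ has $g_1=g_2=0$, with Hurwitz polynomials $1$ and $2b$. It contributes $3\cdot\frac{\epsilon^3-\epsilon}{12}\cdot2b$. Their sum is
\[
\frac{(\epsilon^3-\epsilon)(\epsilon+2b)}{4}=\frac{d^2(\epsilon^2+b^2-1)}4-\frac{b^2(\epsilon^2+d^2-1)}4,
\]
which is the difference of the two one-part polynomials computed in \cite{GJV}.
\end{example}

\begin{thebibliography}{BDKLM}

\bibitem[AF]{AF} D. Abramovich and B. Fantechi, \emph{Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa 16 (2016).

\bibitem[AP]{AP} A. Abreu and N. Pagani, \emph{Wall-crossing of universal Brill--Noether classes}, arXiv:2303.16836.

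\bibitem[Al]{Al} V. Alexeev, \emph{Compactified Jacobians and Torelli map}, Publ. Res. Inst. Math. Sci. 40 (2004).

\bibitem[Ar]{Ar} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).

\bibitem[BHPSS]{BHPSS} Y. Bae, D. Holmes, R. Pandharipande, J. Schmitt and R. Schwarz, \emph{Pixton's formula and Abel--Jacobi theory on the Picard stack}, arXiv:2004.08676.

\bibitem[BMP]{BMP} Y. Bae, S. Molcho and A. Pixton, \emph{Fourier transforms and Abel--Jacobi theory}, arXiv:2506.06116.

\bibitem[BaV]{BaV} W. Baldoni-Silva and M. Vergne, \emph{Residues formulae for volumes and Ehrhart polynomials of convex polytopes}, arXiv:math/0103097.

\bibitem[Be]{Be} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).

\bibitem[BCM]{BCM} A. Bertram, R. Cavalieri and H. Markwig, \emph{Polynomiality, wall crossings and tropical geometry of rational double Hurwitz cycles}, arXiv:1209.5789.

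\bibitem[BDKLM]{BDKLM} G. Borot, N. Do, M. Karev, D. Lewa\'nski and E. Moskovsky, \emph{Double Hurwitz numbers: polynomiality, topological recursion and intersection theory}, arXiv:2002.00900.

\bibitem[BoV]{BoV} A. Boysal and M. Vergne, \emph{Paradan's wall crossing formula for partition functions and Khovanski--Pukhlikov differential operator}, arXiv:0803.2810.

\bibitem[BrV]{BrV} M. Brion and M. Vergne, \emph{Arrangements of hyperplanes I: Rational functions and Jeffrey--Kirwan residue}, arXiv:math/9903178.

\bibitem[CMKV]{CMKV} S. Casalaina-Martin, J. L. Kass and F. Viviani, \emph{The singularities and birational geometry of the universal compactified Jacobian}, arXiv:1408.3494.

\bibitem[Ca]{Ca} R. Cavalieri, \emph{Hurwitz theory and the double ramification cycle}, arXiv:1410.8550.

\bibitem[CJM10]{CJM10} R. Cavalieri, P. Johnson and H. Markwig, \emph{Tropical Hurwitz numbers}, J. Algebraic Combin. 32 (2010).

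\bibitem[CJM11]{CJM11} R. Cavalieri, P. Johnson and H. Markwig, \emph{Wall crossings for double Hurwitz numbers}, Adv. Math. 228 (2011).

\bibitem[CM]{CM} R. Cavalieri and S. Marcus, \emph{A geometric perspective on the piecewise polynomiality of double Hurwitz numbers}, arXiv:1310.4040.

\bibitem[CMR]{CMR} R. Cavalieri, H. Markwig and D. Ranganathan, \emph{Pluricanonical cycles and tropical covers}, arXiv:2206.14034.

\bibitem[DL]{DL} N. Do and D. Lewa\'nski, \emph{On the Goulden--Jackson--Vakil conjecture for double Hurwitz numbers}, arXiv:2003.08043.

\bibitem[ELSV]{ELSV} T. Ekedahl, S. Lando, M. Shapiro and A. Vainshtein, \emph{Hurwitz numbers and intersections on moduli spaces of curves}, Invent. Math. 146 (2001).

\bibitem[Es]{Es} E. Esteves, \emph{Compactifying the relative Jacobian over families of reduced curves}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[Fa]{Fa} G. Faltings, \emph{Moduli-stacks for bundles on semistable curves}, Math. Ann. 304 (1996).

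\bibitem[GJV]{GJV} I. Goulden, D. Jackson and R. Vakil, \emph{Towards the geometry of double Hurwitz numbers}, Adv. Math. 198 (2005).

\bibitem[JK]{JK} L. Jeffrey and F. Kirwan, \emph{Localization for nonabelian group actions}, Topology 34 (1995).

\bibitem[Jo]{Jo} P. Johnson, \emph{Double Hurwitz numbers via the infinite wedge}, arXiv:1008.3266.

\bibitem[JPT]{JPT} P. Johnson, R. Pandharipande and H.-H. Tseng, \emph{Abelian Hurwitz--Hodge integrals}, Michigan Math. J. 60 (2011).

\bibitem[KP]{KP} J. L. Kass and N. Pagani, \emph{The stability space of compactified universal Jacobians}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Li]{Li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).

\bibitem[MP]{MP} D. Maulik and R. Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

\bibitem[Mu]{Mu} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

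\bibitem[MV]{MV} \emph{KdV for completed Masur--Veech volumes and the ADGZZ large genus conjecture for REL Zero}, arXiv:2612.23334.

\bibitem[Pa]{Pa} P.-E. Paradan, \emph{Jump formulas in Hamiltonian geometry}, arXiv:math/0411306.

\bibitem[Sp]{Sp} P. Spelier, \emph{Polynomiality of the double ramification cycle}, preprint, 2024.

\bibitem[SV]{SV} A. Szenes and M. Vergne, \emph{Residue formulae for vector partitions and Euler--MacLaurin sums}, arXiv:math/0202253.

\bibitem[TW]{TW} C. Teleman and C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).

\end{thebibliography}

\end{document}
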